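\documentclass[a4paper,leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\qm}{\mathbf{q}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
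\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\begin{center}
{\LARGE\bf The Singer conjecture for Coxeter groups and weighted $L^2$-homology over right-angled Hecke von Neumann algebras\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}
\footnotetext{\textit{MSC classification:} 20F55; 20J05, 46L10, 20C08, 05E45, 16K40}
\footnotetext{\textit{Keywords:} Singer conjecture, Charney--Davis conjecture, Hecke von Neumann algebra, weighted $L^2$-Betti number, Hughes-free division ring, right-angled building}}

\noindent\textbf{Abstract}.
We prove the Singer conjecture for Coxeter groups in all dimensions, and for closed aspherical manifolds whose fundamental group virtually embeds into a right-angled Artin group. The Charney--Davis conjecture on flag triangulations of spheres follows. The proof uses tensor squares of cohomology classes, working in characteristic two. We then place all multiparameter Hecke von Neumann algebras of a right-angled Coxeter group inside one group von Neumann algebra, and deduce the right-angled case of the weighted Singer conjecture of Davis, Dymara, Januszkiewicz and Okun.

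\section{Introduction}

The Singer conjecture predicts that the $L^2$-Betti numbers of a closed aspherical $n$-manifold vanish outside degree $n/2$ \cite[Chapter 11]{Luc02}. Coxeter groups are one of its main test cases, because a Coxeter group whose nerve is a sphere acts properly and cocompactly on a contractible homology manifold, its Davis complex \cite{Dav08}. The same setting gave rise to the Hecke von Neumann algebras $\cN_\qm(W)$. Dimensions over these algebras define weighted Betti numbers $b_i^\qm(W)$, which equal the usual $L^2$-Betti numbers $b_i^{(2)}(W)$ at $\qm=\mathbf 1$ \cite{Dym06,DDJO07}.

The right-angled case has received most attention. Its nerves are exactly the flag complexes, and the predicted sign of the Euler characteristic is an inequality between face numbers, conjectured by Charney and Davis \cite{CD95}. Davis and Okun proved the Singer conjecture for right-angled Coxeter groups in dimension $n\le 4$ \cite{DO01}, and Okun and Schreve extended this to all Coxeter groups in these dimensions \cite{OS16}. In higher dimensions, the best results known to us concern special nerves, such as the barycentric subdivisions treated by Avramidi, Okun and Schreve \cite{AOS24b}.

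A related result is the computation of the centre of $\cN_\qm(W)$ for right-angled $W$ by Raum and Skalski \cite{RS20}, which extends work of Garncarek \cite{Gar16}. It compares two kinds of vectors. A square summable joint eigenvector $\eta$ of the Hecke generators gives a central operator $\eta\otimes\eta$, and an induction over the Coxeter graph shows that these operators and the identity span the centre. No consequences for weighted homology are drawn there. However, both kinds of vectors are the degree zero part of a cohomology theory. For a group $\Gamma$ and a module $M$, eigenvectors of weight one form $H^0(\Gamma;M)$, while central tensors form $H^0(\Gamma;M\otimes M)$. We use a squaring operation in higher degrees, which resembles the passage $\eta\mapsto\eta\otimes\eta$, to show that the absence of central classes rules out classes in $H^*(\Gamma;M)$. This leads to our first main result. Mod~$2$ homology spheres, defined in Section~\ref{sec:coxeter}, include all triangulated spheres.

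\begin{introtheorem}\label{thm:singer}
Let $G$ be one of the following groups.
\begin{itemize}
\item[(i)] A Coxeter group whose nerve is a mod $2$ homology $(n-1)$-sphere.
\item[(ii)] The fundamental group of a closed aspherical $n$-manifold, having a finite index subgroup that embeds into a right-angled Artin group.
\end{itemize}
Then $b_i^{(2)}(G)=0$ for all $i\neq n/2$.
\end{introtheorem}

By \cite{Ago13,HW08}, case (ii) covers all closed aspherical manifolds with cubulated word hyperbolic fundamental group.

The proof needs two ingredients. The first is Steenrod's external square, which we show to be non-zero by an algebraic form of Smith theory; compare \cite{LT16} for a related argument with bimodules. The second is the choice of $M$ as a division ring of fractions of $\F\Gamma$, for which we rely on the theory of Cohn, Hughes and Lewin. $\Tor$-groups of such division rings were put to a different use in \cite{JL25}. Earlier work already pointed to the prime two. The mod $2$ van Kampen obstruction was related to $L^2$-homology in \cite{DO01,ADOS16}, while the mod $p$ analogue of the Singer conjecture fails for odd $p$ \cite{AOS21}. We were also guided by the use of squares in characteristic two in the proof of the $g$-conjecture by Papadakis and Petrotou \cite{PP20}.

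Theorem~\ref{thm:singer} settles the Charney--Davis conjecture. It was known for spheres of dimension at most three \cite{DO01} and for special families, notably barycentric subdivisions \cite{Kar06}.

\begin{introcorollary}\label{cor:charney-davis}
Every flag mod $2$ homology sphere $L$ of dimension $2m-1$ satisfies
\[
(-1)^m\sum_{\sigma\in L}\Bigl(-\frac12\Bigr)^{|\sigma|}\ \ge\ 0,
\]
where the sum includes the empty simplex and $|\sigma|$ is the number of vertices of $\sigma$. Consequently, every closed $2m$-manifold $X$ with a non-positively curved cubical structure satisfies $(-1)^m\chi(X)\ge0$.
\end{introcorollary}

We then turn to arbitrary parameters. The weighted Singer conjecture was formulated in \cite[Conjecture 14.7]{DDJO07}, where it is proved for right-angled groups in dimension at most four. Further cases in dimensions three and four appear in \cite{Mog15}. We combine the description of Hecke algebras as graph products, as in \cite{RS20}, with induction over single vertices. Together they show that the effect of changing one parameter is controlled by the link of the corresponding vertex.

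\begin{introtheorem}\label{thm:weighted}
Let $(W,S)$ be a right-angled Coxeter system whose nerve is a mod $2$ homology $(n-1)$-sphere.
\begin{itemize}
\item If $\qm\in(0,1]^S$, then $b_i^\qm(W)=0$ for all $i>n/2$.
\item If $\qm\in[1,\infty)^S$, then $b_i^\qm(W)=0$ for all $i<n/2$.
\end{itemize}
\end{introtheorem}

For integer parameters this is a statement about right-angled buildings and their standard lattices.

\begin{introcorollary}\label{cor:buildings}
Let $G$ be a graph product of non-trivial finite groups over the $1$-skeleton of a flag mod $2$ homology $(n-1)$-sphere. Then $b_i^{(2)}(G)=0$ for all $i<n/2$.
\end{introcorollary}

We do not prove the weighted conjecture for Coxeter groups that are not right-angled, nor Gal's strengthening of the Charney--Davis conjecture \cite{Gal05}.

Section~\ref{sec:preliminaries} fixes notation and states the results we quote. Theorem~\ref{thm:singer} and Corollary~\ref{cor:charney-davis} are proved in Section~\ref{sec:vanishing}. Section~\ref{sec:graph-products} compares different parameters and contains the proofs of Theorem~\ref{thm:weighted} and Corollary~\ref{cor:buildings}.

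\section{Preliminaries}\label{sec:preliminaries}

\subsection{Coxeter systems and Poincar\'e duality}\label{sec:coxeter}

We refer to \cite{Dav08} for Coxeter groups and to \cite{Luc02} for $L^2$-Betti numbers. All Coxeter systems $(W,S)$ have finite $S$. The \emph{nerve} $L$ is the simplicial complex of all subsets of $S$ that generate a finite subgroup, including the empty set. In the right-angled case these are the sets of pairwise commuting generators, so $L$ is a flag complex. Every finite flag complex arises in this way.

A finite simplicial complex $L$ is a \emph{mod $2$ homology $(n-1)$-sphere} if the link of every simplex $\sigma\in L$, including $\sigma=\emptyset$, has the reduced $\F$-homology of a sphere of dimension $n-1-|\sigma|$. For $n=0$ this means $L=\{\emptyset\}$. The link $\Lk(s)$ of a vertex is then a mod $2$ homology $(n-2)$-sphere.

Let $\Gamma$ be a group with a finite classifying space. It satisfies \emph{mod $2$ Poincar\'e duality in dimension $n$} if
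\begin{equation}\label{eq:duality}
H^j(\Gamma;N)\cong H_{n-j}(\Gamma;N)\qquad\text{for all $j$ and all $\F\Gamma$-modules $N$.}
\end{equation}
By the Bieri--Eckmann criterion \cite{Bie81}, this holds if $H^*(\Gamma;\F\Gamma)$ is one-dimensional and concentrated in degree $n$.

A group is \emph{bi-orderable} if it has a total order invariant under left and right multiplication. It is \emph{poly-free} if it has a finite subnormal series with free quotients, of possibly infinite rank. Both properties pass to subgroups. Bi-orderable groups are \emph{locally indicable}, that is, each of their non-trivial finitely generated subgroups maps onto $\ZZ$.

\begin{lemma}\label{lem:finite-index}
Every group $G$ as in Theorem~\ref{thm:singer} has a finite index subgroup $\Gamma$ that is bi-orderable and poly-free, has a finite classifying space, and satisfies mod $2$ Poincar\'e duality in dimension $n$.
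\end{lemma}

\begin{proof}
Every finitely generated Coxeter group has a finite index subgroup that embeds into a right-angled Artin group \cite{HW10}. So in both cases there is a finite index subgroup $\Gamma\le G$ contained in a right-angled Artin group $A$, which we may take to be finitely generated.

The group $A$ is bi-orderable \cite{DT92}. It is an HNN extension of the subgroup $A'$ generated by all standard generators but one. The kernel of the retraction $A\to A'$ meets all conjugates of $A'$ trivially, so it acts freely on the Bass--Serre tree and is free. By induction $A$ is poly-free. Hence $\Gamma$ is bi-orderable and poly-free.

In case (ii), $\Gamma$ is the fundamental group of a closed aspherical $n$-manifold, which has the homotopy type of a finite complex and satisfies Poincar\'e duality. In case (i), the torsion-free group $\Gamma$ acts freely and cocompactly on the Davis complex $\Sigma$. This complex is contractible and all its vertex links are isomorphic to the nerve \cite[Chapters 7 and 8]{Dav08}. So it is an $\F$-homology $n$-manifold, and
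\[
H^j(\Gamma;\F\Gamma)\cong H^j_c(\Sigma;\F)\cong H_{n-j}(\Sigma;\F).
\]
The Bieri--Eckmann criterion applies.
\end{proof}

\subsection{Hecke von Neumann algebras and weighted homology}\label{sec:hecke}

Let $(W,S)$ be right-angled with nerve $L$, and let $\qm\in\RR_{>0}^S$. The Hecke algebra $\CC_\qm[W]$ is the $*$-algebra generated by self-adjoint elements $T_s$, $s\in S$, with relations
\[
(T_s-q_s^{1/2})(T_s+q_s^{-1/2})=0,\qquad T_sT_t=T_tT_s\quad\text{for }\{s,t\}\in L .
\]
The products $T_w$ along reduced words form a basis, and $\tau(T_w)=\delta_{w,e}$ is a tracial state. Its GNS completion is the Hecke von Neumann algebra $\cN_\qm(W)$. The spectral projection $h_s$ of $T_s$ for the eigenvalue $-q_s^{-1/2}$ has trace $q_s/(1+q_s)$.

More generally, let $\cM$ be a von Neumann algebra with a faithful normal tracial state. Let $h=(h_s)_{s\in S}$ be projections in $\cM$ such that $h_s$ and $h_t$ commute whenever $\{s,t\}\in L$. Put $h_\sigma=\prod_{s\in\sigma}h_s$, fix a total order on $S$, and define
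\begin{equation}\label{eq:complex}
C_i(L,h)=\bigoplus_{\sigma\in L,\ |\sigma|=i}h_\sigma L^2(\cM).
\end{equation}
On the summand of $\sigma=\{s_1<\dots<s_i\}$, the boundary map is the sum over $j$ of $(-1)^{j-1}$ times the inclusion $h_\sigma L^2(\cM)\subset h_{\sigma\setminus s_j}L^2(\cM)$. This is a complex of Hilbert right $\cM$-modules. We write $b_i(L,h)$ for the dimension of its reduced homology, which is independent of the order on $S$. It is the trace of the kernel projection of the Laplacian, a matrix over the $*$-algebra generated by the $h_s$. So $b_i(L,h)$ is unchanged under trace preserving inclusions of $\cM$.

For $\cM=\cN_\qm(W)$ and the spectral projections above, \eqref{eq:complex} is the weighted chain complex of the Davis complex with its cubical cell structure; see \cite[Section 8]{DDJO07} and \cite[Chapter 20]{Dav08}. Thus
\[
b_i^\qm(W)=b_i(L,h),\qquad b_i^{\mathbf 1}(W)=b_i^{(2)}(W).
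\]
The reduced homology in degree zero is $\bigcap_s\ker h_s$. This is the space of square summable Hecke eigenvectors of weight $(q_s^{1/2})_{s\in S}$ described in \cite[Proposition 2.3]{RS20}.

\subsection{Division rings of fractions}\label{sec:division}

Let $E*G$ be a crossed product of a division ring $E$ with a locally indicable group $G$. A \emph{division ring of fractions} of $E*G$ is a division ring $D$ that contains $E*G$ and is generated by it as a division ring. For $H\le G$, let $D_H$ be the division subring generated by $E*H$. One calls $D$ \emph{Hughes-free} if the following holds. Whenever $H\le G$ is finitely generated and $H/N$ is an infinite cyclic quotient generated by $tN$, the powers of $t$ are linearly independent over $D_N$. Since $t$ normalises $D_N$, left and right independence are equivalent here.

A square matrix of size $r$ is \emph{full} if it is not the product of an $r\times(r-1)$ and an $(r-1)\times r$ matrix. We quote three results.

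\begin{theorem}\label{thm:quoted}
Let $G$ be a countable locally indicable group.
\begin{itemize}
\item[(i)] Any two Hughes-free division rings of fractions of $E*G$ are isomorphic over $E*G$ \cite{Hug70,DHS04}.
\item[(ii)] If $G$ is free, then all left and right ideals of $E*G$ are free, and the ring obtained from $E*G$ by universally inverting all full matrices is a division ring of fractions \cite{Coh95}. It is Hughes-free \cite{Lew74}; see also \cite{Jai21} for crossed products.
\item[(iii)] The division closure of $\QQ G$ in the algebra of operators affiliated with the group von Neumann algebra of $G$ is a Hughes-free division ring of fractions. The rank of a matrix over $\QQ G$, computed in this division ring, is its von Neumann rank \cite{JL20}.
\end{itemize}
\end{theorem}

Now let $\Gamma$ be a countable group with a fixed bi-invariant order. The formal series over $\F$ with well-ordered support in $\Gamma$ form the Mal'cev--Neumann division ring $\F((\Gamma))$. For $H\le\Gamma$, we write $D_H$ for the division subring generated by $\F H$, and we put $D=D_\Gamma$. Elements of $D_H$ lie in $\F((H))$, so they are supported in $H$. Comparing supports gives the following property.
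\begin{equation}\label{eq:cosets}
\text{Representatives of distinct cosets $Hg$ are left linearly independent over $D_H$.}
\end{equation}
In particular, $D$ is Hughes-free. So is the opposite ring $D^{\mathrm{op}}$, with $\F\Gamma$ embedded via $g\mapsto g^{-1}$. By Theorem~\ref{thm:quoted}(i), inversion extends to an anti-automorphism of $D$.

For a left $\Gamma$-module $M$, let $M^\sharp$ be the right module with $m\cdot g=g^{-1}m$. The anti-automorphism is an isomorphism of right $\Gamma$-modules
\begin{equation}\label{eq:sharp}
D^\sharp\cong D .
\end{equation}

\section{Vanishing outside the middle dimension}\label{sec:vanishing}

Section~\ref{sec:squares} shows that a non-zero class in $H^i(\Gamma;M)$ forces $H^j(\Gamma;M\otimes M)\neq0$ for some $j\le 2i$. In Section~\ref{sec:tor} we prove a $\Tor$-vanishing result for $D$, which by duality makes $H^j(\Gamma;D\otimes D)$ vanish for $j<n$. Section~\ref{sec:char-zero} compares characteristics two and zero, and Section~\ref{sec:proofs} assembles the proofs. Unadorned tensor products are over $\F$ and carry the diagonal action.

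\subsection{Homological aspects: from eigenvectors to central vectors}\label{sec:squares}

For $i=0$, the next lemma says that a non-zero invariant vector $\eta$ gives a non-zero invariant tensor $\eta\otimes\eta$.

\begin{lemma}\label{lem:square}
Let $\Gamma$ be a group with a finite classifying space, let $M$ be an $\F\Gamma$-module and let $i\ge0$. If $H^j(\Gamma;M\otimes M)=0$ for all $j\le 2i$, then $H^i(\Gamma;M)=0$.
\end{lemma}

\begin{proof}
Let $P$ be the cellular $\F$-chain complex of the universal cover of a finite classifying space. Let $X$ be a homogeneous $\F\Gamma$-basis of $P$, which is a finite set. Put
\[
C=\Hom_\Gamma(P,M),\qquad B=\Hom_\Gamma(P\otimes P,M\otimes M),
\]
and denote all coboundary maps by $\delta$. Both $P$ and $P\otimes P$ are free resolutions of $\F$. So $C$ computes $H^*(\Gamma;M)$ and $B$ computes $H^*(\Gamma;M\otimes M)$. Both complexes are concentrated in finitely many non-negative degrees.

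Let $T$ be the flip on $C\otimes C$. On $B$, let $T$ be the involution $(Tf)(x\otimes y)=\operatorname{flip}(f(y\otimes x))$. There are no signs in characteristic two, so $T$ commutes with $\delta$ in both cases. The formula
\[
\iota(u\otimes v)(x\otimes y)=u(x)\otimes v(y)
\]
defines a chain map $\iota\colon C\otimes C\to B$ that commutes with $T$.

\begin{claim}\label{claim:free}
The map $\iota$ is injective, and $\ker(1+T)=\operatorname{im}(1+T)$ in every degree of the quotient complex $Q=B/\iota(C\otimes C)$.
\end{claim}

\begin{proof}[Proof of the claim]
The elements $x\otimes gy$, with $x,y\in X$ and $g\in\Gamma$, form an $\F\Gamma$-basis of $P\otimes P$. Evaluation on them identifies $B$ with a direct product of copies of $M\otimes M$ indexed by the triples $(x,y,g)$. As $X$ is finite, composing $\iota$ with the projection onto the coordinates $(x,y,e)$ gives an isomorphism. Hence $\iota$ is injective, and its image has the graded, $T$-invariant complement
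\[
B'=\{f\in B\mid f(x\otimes y)=0\text{ for all }x,y\in X\}.
\]
We have
\[
(Tf)(x\otimes gy)=\operatorname{flip}\bigl(g\,f(y\otimes g^{-1}x)\bigr),
\]
so $T$ interchanges the coordinates $(x,y,g)$ and $(y,x,g^{-1})$. A group with a finite classifying space is torsion-free, so these coordinates are distinct if $g\ne e$. Choosing one coordinate from each pair, we obtain a graded decomposition $B'=B''\oplus TB''$. An element $a+Tb$ with $a,b\in B''$ is killed by $1+T$ exactly when $a=b$, in which case it equals $(1+T)a$. Since $Q\cong B'$ as graded spaces with involution, the claim follows.
\end{proof}

On the total spaces of $C\otimes C$, $B$ and $Q$, consider the inhomogeneous operator
\[
\partial=\delta+(1+T).
\]
It satisfies $\partial^2=0$, because $\delta$ and $1+T$ commute and both have square zero.

\begin{claim}\label{claim:localisation}
If $c\in C\otimes C$ and $\iota(c)\in\partial B$, then $c\in\partial(C\otimes C)$.
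\end{claim}

\begin{proof}[Proof of the claim]
Let $y\in Q$ be a non-zero element with $\partial y=0$. Its component of lowest degree is killed by $1+T$. By Claim~\ref{claim:free}, this component equals $(1+T)a$ for some homogeneous $a$. Then $y+\partial a$ is a $\partial$-cycle supported in strictly higher degrees. Since $Q$ is bounded, iterating shows that every $\partial$-cycle in $Q$ is a $\partial$-boundary.

Now let $\iota(c)=\partial w$. The image of $w$ in $Q$ is a $\partial$-cycle, so $w=\partial v+\iota(c')$ for some $v\in B$ and $c'\in C\otimes C$. Hence $\iota(c)=\iota(\partial c')$, and so $c=\partial c'$.
\end{proof}

Suppose that $u\in C^i$ is a cocycle but not a coboundary. Choose a linear functional $\varphi\colon C\to\F$ with $\varphi(\delta C)=0$ and $\varphi(u)=1$. Then $\varphi\otimes\varphi$ vanishes on the images of $\delta$ and of $1+T$, and takes the value $1$ on $u\otimes u$. So $u\otimes u\notin\partial(C\otimes C)$. By Claim~\ref{claim:localisation}, the element $z=\iota(u\otimes u)\in B^{2i}$ is not in $\partial B$.

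On the other hand, $\delta z=0$ and $(1+T)z=0$. As $H^{2i}(B)=0$, there is $w_{2i-1}\in B^{2i-1}$ with $\delta w_{2i-1}=z$. We choose $w_{j-1}\in B^{j-1}$ successively such that
\[
\delta w_{j-1}=(1+T)w_j\qquad\text{for }j=2i-1,\dots,0,
\]
where necessarily $w_{-1}=0$. This is possible because $H^j(B)=0$ and the right-hand side is a cocycle. Indeed, its coboundary $(1+T)\delta w_j$ equals $(1+T)z=0$ at the first step and $(1+T)^2w_{j+1}=0$ afterwards. Summing these equations gives $z=\partial(\sum_j w_j)$, which is a contradiction.
\end{proof}

\subsection{Ring theoretic aspects: induction along free quotients}\label{sec:tor}

We keep the notation of Section~\ref{sec:division}. The argument for $\Tor_1$ below is standard in the theory of universal localisation \cite[Chapter 4]{Sch85}.

\begin{proposition}\label{prop:tor}
Let $\Gamma$ be a countable bi-ordered group and let $H\le\Gamma$ be poly-free. Then multiplication $D_H\otimes_{\F H}D_H\to D_H$ is bijective, and
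\[
\Tor_j^{\F H}(D_H,D_H)=0\qquad\text{for all }j\ge1 .
\]
\end{proposition}

\begin{proof}
The statement is clear for the trivial group. By induction on the length of a subnormal series, we may assume that it holds for a normal subgroup $N\trianglelefteq H$ with free quotient $F=H/N$.

Conjugation by $H$ preserves $\F N$, and hence $D_N$. Let $R\subset D_H$ be the subring generated by $D_N$ and $H$. By \eqref{eq:cosets},
\[
R=\bigoplus_{Nh\in F}D_Nh\cong D_N\otimes_{\F N}\F H ,
\]
so $R$ is a crossed product $D_N*F$. If $F'\le F$ has preimage $H'\le H$, then the division subring generated by $D_N*F'$ is $D_{H'}$. Applying \eqref{eq:cosets} to such preimages shows that $D_H$ is a Hughes-free division ring of fractions of $D_N*F$. By Theorem~\ref{thm:quoted}(i) and (ii), the ring $R$ is hereditary and $D_H$ is its universal localisation at the full matrices.

We first compute $\Tor$ over $R$. A universal localisation is an epimorphism of rings. So $D_H\otimes_RD_H\cong D_H$, and $R$-linear maps between $D_H$-modules are $D_H$-linear. Since $R$ is hereditary, $\Tor^R_j$ vanishes for $j\ge2$.

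A left $R$-module comes from a $D_H$-module if and only if every full matrix acts bijectively on columns over it. By the five lemma, this condition is stable under extensions. So an extension of the $R$-module $D_H$ by a left $D_H$-module $Y$ is an extension of $D_H$-modules, and therefore splits. Taking $Y=\Hom_{\F}(D_H,\F)$, we obtain
\[
\Hom_{\F}\bigl(\Tor_1^R(D_H,D_H),\F\bigr)\cong\Ext^1_R(D_H,Y)=0 .
\]
Thus $\Tor_j^R(D_H,D_H)=0$ for all $j\ge1$.

It remains to replace $R$ by $\F H$. Since $\F H$ is free over $\F N$, we have
\[
\Tor_j^{\F H}(R,D_H)\cong\Tor_j^{\F N}(D_N,D_H).
\]
As a left $D_N$-module, $D_H$ is a direct sum of copies of $D_N$. By the induction hypothesis, these groups vanish for $j\ge1$, and multiplication $R\otimes_{\F H}D_H\to D_H$ is bijective. So free right $R$-modules are acyclic for the functor $-\otimes_{\F H}D_H$, and on them this functor agrees with $-\otimes_RD_H$. A free resolution of the right $R$-module $D_H$ therefore gives
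\[
\Tor_j^{\F H}(D_H,D_H)\cong\Tor_j^R(D_H,D_H)\qquad\text{for all }j\ge0 .
\]
In degree zero this is the natural map, which finishes the induction.
\end{proof}

\subsection{Passing to characteristic zero}\label{sec:char-zero}

Comparisons of the following kind are known from the study of homology growth; see \cite{AOS24a}. We give a direct proof.

\begin{lemma}\label{lem:rank}
Let $\Gamma$ be a countable bi-ordered group, let $A$ be a matrix over $\ZZ\Gamma$, and let $\bar A$ be its reduction modulo $2$. Then the von Neumann rank of $A$ is at least $\rk_D\bar A$.
\end{lemma}

\begin{proof}
Let $\cO$ be the set of formal series $\sum_g a_gg$, with $2$-adic integer coefficients, such that $\{g\mid 2^m\nmid a_g\}$ is well-ordered for every $m$. This is the inverse limit of the Mal'cev--Neumann rings $(\ZZ/2^m\ZZ)((\Gamma))$. It is a $2$-adically complete and separated ring without $2$-torsion, and $\cO/2\cO=\F((\Gamma))$.

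By the geometric series, a square matrix over $\cO$ is invertible if its reduction is. In particular, every non-zero element of $\cO$ is a power of $2$ times a unit. So $K=\cO[1/2]$ is a division ring containing $\QQ\Gamma$.

For $H\le\Gamma$, the same construction shows that the series in $K$ supported in $H$ form a division subring. Comparing supports as in \eqref{eq:cosets}, we see that the division subring of $K$ generated by $\QQ\Gamma$ is Hughes-free. By Theorem~\ref{thm:quoted}(i) and (iii), the von Neumann rank of $A$ equals $\rk_KA$.

Finally, let $r=\rk_D\bar A$. Some $r\times r$ submatrix of $\bar A$ is invertible over $D\subset\cO/2\cO$. The corresponding submatrix of $A$ is invertible over $\cO$, so $\rk_KA\ge r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:singer} and Corollary \ref{cor:charney-davis}}\label{sec:proofs}

\begin{theorem}\label{thm:general}
Let $\Gamma$ be a bi-orderable, poly-free group that has a finite classifying space and satisfies mod $2$ Poincar\'e duality in dimension $n$. Then $H_i(\Gamma;D)=0$ and $b_i^{(2)}(\Gamma)=0$ for all $i\ne n/2$.
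\end{theorem}

\begin{proof}
For left $\F\Gamma$-modules $M$ and $N$, we have $H_j(\Gamma;M\otimes N)\cong\Tor_j^{\F\Gamma}(M^\sharp,N)$. Combining \eqref{eq:duality}, \eqref{eq:sharp} and Proposition~\ref{prop:tor}, we find
\[
H^j(\Gamma;D\otimes D)\cong H_{n-j}(\Gamma;D\otimes D)\cong\Tor_{n-j}^{\F\Gamma}(D,D)=0\qquad\text{for }j<n .
\]
So Lemma~\ref{lem:square} gives $H^i(\Gamma;D)=0$ whenever $2i<n$.

Let $P$ be the integral cellular chain complex of the universal cover of a finite classifying space, and put $\beta_i=\dim_DH_i(D\otimes_{\ZZ\Gamma}P)$. The complex $\Hom_\Gamma(P,D)$ is the $D$-linear dual of $D\otimes_{\ZZ\Gamma}P$. Hence $\beta_i=0$ for $2i<n$. Moreover, \eqref{eq:sharp} and \eqref{eq:duality} give
\[
H_i(D\otimes_{\ZZ\Gamma}P)\cong H_i(\Gamma;D)\cong H^{n-i}(\Gamma;D),
\]
which vanishes for $2i>n$. So $\beta_i=0$ and $H_i(\Gamma;D)=0$ for all $i\neq n/2$.

Let $c_i$ be the rank of $P_i$, and let $A_i$ be the matrix of the $i$-th boundary map. Writing $\rk$ for the von Neumann rank, Lemma~\ref{lem:rank} yields
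\[
b_i^{(2)}(\Gamma)=c_i-\rk A_i-\rk A_{i+1}\le c_i-\rk_D\bar A_i-\rk_D\bar A_{i+1}=\beta_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singer}]
Choose $\Gamma\le G$ as in Lemma~\ref{lem:finite-index}. Since $b_i^{(2)}(\Gamma)=[G:\Gamma]\,b_i^{(2)}(G)$, the result follows from Theorem~\ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:charney-davis}]
Let $W$ be the right-angled Coxeter group with nerve $L$. At $\qm=\mathbf 1$ we have $h_s=(1-s)/2$, so the summand of $\sigma$ in \eqref{eq:complex} has dimension $2^{-|\sigma|}$. The Euler--Poincar\'e formula and Theorem~\ref{thm:singer} give
\[
\sum_{\sigma\in L}\Bigl(-\frac12\Bigr)^{|\sigma|}=\sum_i(-1)^ib_i^{(2)}(W)=(-1)^mb_m^{(2)}(W).
\]
This proves the first statement. The second is deduced as in \cite{CD95}. The vertex links of $X$ are flag complexes by non-positive curvature, and they are mod $2$ homology $(2m-1)$-spheres because $X$ is a manifold. Since a $k$-cube has $2^k$ corners,
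\[
\chi(X)=\sum_v\ \sum_{\sigma\in\Lk(v)}\Bigl(-\frac12\Bigr)^{|\sigma|},
\]
and the first statement applies to each vertex $v$.
\end{proof}

\begin{example}
Let $L$ be a flag triangulation of the $5$-sphere with $f_0$ vertices, $f_1$ edges and $f_2$ triangles. Using the Dehn--Sommerville relations, the only possibly non-zero $L^2$-Betti number of its right-angled Coxeter group is
\[
b_3^{(2)}(W)=\frac{f_2-6f_1+22f_0-64}{64}.
\]
In particular, $f_2\ge 6f_1-22f_0+64$. The boundary of the cross-polytope has $(f_0,f_1,f_2)=(12,60,160)$ and gives equality. The join of three pentagons has $(f_0,f_1,f_2)=(15,90,275)$ and gives $1/64=(1/4)^3$, in agreement with the K\"unneth formula.
\end{example}

\begin{remark}
Proposition~\ref{prop:tor} holds over every field, with the same proof. Characteristic two is needed in Lemma~\ref{lem:square}, where it makes $1+T$ a differential. This is why the argument does not conflict with the examples of \cite{AOS21}, which have linear mod $p$ homology growth outside the middle dimension for odd $p$.
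\end{remark}

\section{Graph products and change of parameters}\label{sec:graph-products}

In \cite[Section 4]{RS20}, the algebras $\cN_\qm(W)$ are obtained as graph products of two-dimensional algebras whose states vary with $\qm$; see \cite{CF17} for the general construction. We enlarge each vertex algebra to a diffuse one. The eigenprojections for different parameters then become nested, so that their chain complexes can be compared.

Fix a right-angled Coxeter system $(W,S)$ with nerve $L$. Let $A$ be the right-angled Artin group with generators $g_s$, $s\in S$, in which $g_s$ and $g_t$ commute for $\{s,t\}\in L$. Let $(\cM,\tau)$ be its group von Neumann algebra. We identify the subalgebra $\cM_s$ generated by $g_s$ with $L^\infty[0,1]$ in a trace preserving way. For $q>0$, let $h_s(q)\in\cM_s$ be the indicator function of $[0,q/(1+q)]$. These projections increase with $q$. We write $h(\qm)=(h_s(q_s))_{s\in S}$.

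\begin{proposition}\label{prop:embedding}
Let $S'\subset S$, let $L'\subset L$ be the full subcomplex on $S'$, and let $W'=\langle S'\rangle$. For every $\qm\in\RR_{>0}^{S'}$, there is a trace preserving embedding $\cN_\qm(W')\to\cM$ that maps $h_s$ to $h_s(q_s)$. In particular,
\[
b_i^\qm(W')=b_i(L',h(\qm))\qquad\text{for all }i.
\]
\end{proposition}

\begin{proof}
The self-adjoint elements
\[
\tilde T_s=q_s^{1/2}\bigl(1-h_s(q_s)\bigr)-q_s^{-1/2}h_s(q_s)\in\cM_s,\qquad s\in S',
\]
have trace zero and satisfy the relations of $\CC_\qm[W']$. So $T_s\mapsto\tilde T_s$ defines a $*$-homomorphism.

Let $s_1\dotsm s_r$ be a non-empty reduced word in $W'$. Any two occurrences of the same letter are separated by a letter that does not commute with it. By the normal form theorem for graph products \cite{Gre90}, we have $g_{s_1}^{k_1}\dotsm g_{s_r}^{k_r}\ne e$ whenever all $k_j$ are non-zero. Each $\tilde T_s$ is a bounded strong limit of linear combinations of non-zero powers of $g_s$, for instance of its Fej\'er means. Hence $\tau(\tilde T_{s_1}\dotsm\tilde T_{s_r})=0$.

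The homomorphism thus preserves the trace, and so it extends to an embedding of $\cN_\qm(W')$. The last statement follows from Section~\ref{sec:hecke}.
\end{proof}

Since $L$ is flag, the link of $s\in S$ is the full subcomplex on the neighbours of $s$. It is the nerve of the subgroup $W_{\Lk(s)}$ that they generate. We use the same symbol for a parameter and for its restriction to this subgroup.

\begin{lemma}\label{lem:one-vertex}
Let $\qm,\qm'\in\RR_{>0}^S$ agree outside $s\in S$, and assume that $q'_s\le q_s$. Then, for all $i$,
\[
b_i^{\qm'}(W)\le b_i^{\qm}(W)+b_i^{\qm}(W_{\Lk(s)}),\qquad
b_i^{\qm}(W)\le b_i^{\qm'}(W)+b_{i-1}^{\qm}(W_{\Lk(s)}).
\]
\end{lemma}

\begin{proof}
Order $S$ so that $s$ is the largest element. Write $h=h(\qm)$ and $h'=h(\qm')$, and let $p$ be the projection $h_s-h'_s\in\cM_s$. Since $h'_\sigma\le h_\sigma$ for every $\sigma\in L$, the complex $C(L,h')$ is a closed subcomplex of $C(L,h)$.

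The summands with $s\notin\sigma$ are the same in both complexes. For $\sigma=\rho\cup\{s\}$ with $\rho\in\Lk(s)$, the quotient of the summands is $p\,h_\rho L^2(\cM)$. In the quotient complex, the face that omits $s$ contributes zero, and the other faces give the boundary map of $C(\Lk(s),h)$. We obtain a short exact sequence of complexes of finitely generated Hilbert $\cM$-modules
\[
0\longrightarrow C_*(L,h')\longrightarrow C_*(L,h)\longrightarrow p\,C_{*-1}(\Lk(s),h)\longrightarrow0 .
\]
The projection $p$ commutes with $h_t$ for every neighbour $t$ of $s$. So $p\,C(\Lk(s),h)$ is a direct summand of the complex $C(\Lk(s),h)$, and its Betti numbers are bounded by those of the latter.

By \cite[Theorem 1.21]{Luc02}, reduced homology gives a weakly exact sequence
\[
\overline H_i\bigl(p\,C(\Lk(s),h)\bigr)\to\overline H_i\bigl(C(L,h')\bigr)\to\overline H_i\bigl(C(L,h)\bigr)\to\overline H_{i-1}\bigl(p\,C(\Lk(s),h)\bigr).
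\]
Taking dimensions and applying Proposition~\ref{prop:embedding} to $W$ and to $W_{\Lk(s)}$ proves both inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
We use induction on $n$. For $n=0$, the group $W$ is trivial and has homology only in degree zero. Let $n\ge1$. For every $s\in S$, the link $\Lk(s)$ is a flag mod $2$ homology $(n-2)$-sphere, so the theorem holds for $W_{\Lk(s)}$.

Let $\qm\in(0,1]^S$ and $i>n/2$. We pass from $\mathbf 1$ to $\qm$ by lowering one coordinate at a time. All intermediate parameters lie in $(0,1]^S$. Since $i>(n-1)/2$, the link term in the first inequality of Lemma~\ref{lem:one-vertex} vanishes at every step. Hence $b_i^\qm(W)\le b_i^{(2)}(W)$, which is zero by Theorem~\ref{thm:singer}.

Let $\qm\in[1,\infty)^S$ and $i<n/2$. We now pass from $\mathbf 1$ to $\qm$ by raising one coordinate at a time. Since $i-1<(n-1)/2$, the link term in the second inequality vanishes at every step. Again $b_i^\qm(W)\le b_i^{(2)}(W)=0$.
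\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:buildings}]
Let $(G_s)_{s\in S}$ be the vertex groups, and let $W$ be the right-angled Coxeter group defined by the same graph. The group $G$ acts simply transitively on the chambers of a right-angled building of type $(W,S)$ whose $s$-panels have $q_s+1=|G_s|$ chambers \cite[Chapter 18]{Dav08}. The $L^2$-Betti numbers of such a chamber transitive action are the weighted Betti numbers of $W$, that is, $b_i^{(2)}(G)=b_i^\qm(W)$ \cite[Section 13]{DDJO07}. Since all $q_s\ge1$, Theorem~\ref{thm:weighted} applies.
\end{proof}

\end{document}
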